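\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Gh}{\Gamma_\hbar}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dlog}{d\!\log}
\newcommand{\psum}{\sideset{}{'}\sum}

\begin{document}

\title{Complex Selberg integrals for simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the complex Selberg integrals attached to an arbitrary simple Lie algebra and an arbitrary triple of its finite-dimensional irreducible representations. These integrals over $\CC^n$ form a square matrix whose size is the tensor product multiplicity. We prove that its determinant is an explicit product of complex gamma functions, with exponents governed by Jantzen's sum formula. For multiplicity one this is a closed evaluation of a single integral, which for $\mathfrak{sl}_2$ is the formula of Dotsenko--Fateev and Aomoto. As a consequence we obtain, for all simple Lie algebras, the real Selberg integrals predicted by Mukhin and Varchenko. The evaluation is exact for the Knizhnik--Zamolodchikov integrand, and holds up to a rational function of the coupling for the master function alone.
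\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Exactly computable beta integrals organize much of the theory of hypergeometric functions. They appear as orthogonality measures, as star-triangle relations and as structure constants of two-dimensional conformal field theories. The best known multivariable example is Selberg's integral, see \cite{FW} for a survey. Its version over the complex numbers, found by Dotsenko and Fateev \cite{DF} and by Aomoto \cite{Ao}, determines the operator algebras of the minimal models and of the $SU(2)$ Wess--Zumino--Witten model \cite{ZF}.

Hypergeometric functions over the complex field go back to \cite{GGV} and have lately been studied in connection with spectral problems \cite{MN,BSS}. Sarkissian and Spiridonov \cite{SS} obtained many complex beta integrals on the root systems $A_n$ and $C_n$, in Mellin--Barnes form, as limits of elliptic ones. Among the problems they leave open are the passage to integrals over complex planes, in view of conformal field theory, and the link with representation theory beyond the $3j$- and $6j$-symbols of $SL(2,\CC)$.

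These two themes meet in the integrals of Schechtman and Varchenko \cite{SV1}, which solve the Knizhnik--Zamolodchikov (KZ) equations of a simple Lie algebra $\g$. In the simplest case they depend on three highest weights $\lambda,\mu,\nu$, and for $\g=\mathfrak{sl}_2$ they are Selberg integrals. Mukhin and Varchenko \cite{MV} conjectured that a product of gamma functions appears whenever $V_\nu$ occurs in $V_\lambda\otimes V_\mu$ exactly once. The conjecture specifies neither the domain of integration nor the product. It is known in type $A_n$ when one factor is a symmetric power of the vector representation or of its dual \cite{TV,W}, and for the vector representations of types $B_n$, $C_n$, $D_n$ \cite{MT}. Complex integrals of the first kind were used in Toda field theory \cite{FL}. For generic weights, determinants of such integrals are given by Varchenko's formula \cite{V1} or are controlled by difference equations \cite{MaV}. Dominant integral weights, however, lie on resonances where the cohomology is cut down to a subquotient, and we know of no general evaluation there.

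In this paper we give such an evaluation for all $\g$ and all dominant $\lambda,\mu,\nu$. The complex integrals form a matrix whose size is the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$, and Theorem \ref{main} computes its determinant. Theorem \ref{real} deduces the real integrals of multiplicity one. The proof shows that the logarithms of the determinants form a cocycle on the representation ring, and that this cocycle is determined by its values for one integration variable.

Let us recall the formulas that will be generalized. Put $\boldsymbol\Gamma(x)=\Gamma(x)/\Gamma(1-x)$, the gamma function of the complex field at spin zero. The complex beta integral \cite{GGV} is
\begin{equation}\label{beta}
\int_\CC|t|^{2x-2}|1-t|^{2y-2}\,\frac{d^2t}{\pi}=\frac{\boldsymbol\Gamma(x)\boldsymbol\Gamma(y)}{\boldsymbol\Gamma(x+y)},
\end{equation}
and the complex Selberg integral \cite{DF,Ao} is
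\begin{multline}\label{DFA}
\frac1{n!}\int_{\CC^n}\prod_{a<b}|t_a-t_b|^{4c}\prod_{a=1}^n|t_a|^{2x-2}|1-t_a|^{2y-2}\,\frac{d^2t_a}{\pi}\\
=\prod_{j=0}^{n-1}\frac{\boldsymbol\Gamma(x+jc)\,\boldsymbol\Gamma(y+jc)\,\boldsymbol\Gamma((j+1)c)}{\boldsymbol\Gamma(x+y+(n+j-1)c)\,\boldsymbol\Gamma(c)} .
\end{multline}
Only \eqref{beta} is used in the proofs. It is convenient to rescale the gamma function and to write
\begin{equation}\label{ell}
\Gh(x)=\frac{\Gamma(1+\hbar x)}{\Gamma(1-\hbar x)}=\hbar x\,\boldsymbol\Gamma(\hbar x),\qquad \ell(x)=\log\Gh(x).
\end{equation}
Every Taylor coefficient of $\ell(x)$ in $\hbar$ is an odd polynomial in $x$.

\section{Complex Selberg integrals on root systems}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$, positive roots $R_+$, simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\varpi_i$, weight lattice $P$, dominant weights $P_+$ and Weyl group $W$. The invariant form is normalized by $(\alpha,\alpha)=2$ for short roots. We put
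\[
d_\alpha=\tfrac12(\alpha,\alpha),\quad d_i=d_{\alpha_i},\quad \lambda_\alpha=(\lambda+\rho,\alpha^\vee),\quad C(\lambda)=(\lambda,\lambda+2\rho),
\]
and $w\cdot\lambda=w(\lambda+\rho)-\rho$, where $\rho$ is the half-sum of the positive roots. The generators $e_i,f_i$ satisfy $(e_i,f_i)=1$. The irreducible module $V_\lambda$ carries the symmetric form $\langle\,,\rangle$ for which the highest vector $v_\lambda$ has norm $1$ and $e_i$ is adjoint to $f_i$. It is positive definite on the real span of the vectors $f_{i_1}\cdots f_{i_k}v_\lambda$. The vectors $u,u'$ below are taken real.

For every $\lambda\in P$ let
\[
\chi(\lambda)=\DD^{-1}\sum_{w\in W}\sgn(w)e^{w(\lambda+\rho)},\qquad \DD=\prod_{\alpha\in R_+}(e^{\alpha/2}-e^{-\alpha/2}).
\]
We define $N(\lambda,\mu,\nu)$ for all $\lambda,\mu,\nu\in P$ by
\[
\chi(\lambda)\chi(\mu)=\sum_{\nu\in P_+}N(\lambda,\mu,\nu)\chi(\nu),\qquad N(\lambda,\mu,w\cdot\nu)=\sgn(w)N(\lambda,\mu,\nu).
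\]
For dominant arguments it is the tensor product multiplicity.

Take $l=2$ or $3$ distinct points $z_j\in\CC$ and dominant weights $\Lambda_1,\dots,\Lambda_l,\nu$ with
\[
\Lambda_1+\dots+\Lambda_l-\nu=\sum_i n_i\alpha_i,\qquad n_i\in\mathbb Z_{\ge0},\qquad n=\sum_i n_i .
\]
Colour the variables $t_1,\dots,t_n$ in increasing order, so that $n_i$ of them have colour $i$. If $t_a$ has colour $i$, write $\alpha(a)=\alpha_i$ and $f(a)=f_i$. The master function is
\[
\Phi=\prod_{j<k}(z_k-z_j)^{-(\Lambda_j,\Lambda_k)}\prod_{a,j}(t_a-z_j)^{(\Lambda_j,\alpha(a))}\prod_{a<b}(t_a-t_b)^{-(\alpha(a),\alpha(b))},
\]
and the weight function \cite{SV1} is
\begin{gather*}
\omega=\sum_{S_1\sqcup\dots\sqcup S_l=\{1,\dots,n\}}\omega_{S_1}(z_1)v_{\Lambda_1}\otimes\dots\otimes\omega_{S_l}(z_l)v_{\Lambda_l},\\
\omega_S(z)=\sum\frac{f(a_1)\cdots f(a_k)}{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z)},
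\end{gather*}
where the last sum is over all orderings $(a_1,\dots,a_k)$ of $S$, called chains. Let $\mathcal S_\nu$ be the space of singular vectors of weight $\nu$ in $V_{\Lambda_1}\otimes\dots\otimes V_{\Lambda_l}$. For $u\in\mathcal S_\nu$ put $\varphi_u=\langle u,\omega\rangle$. The complex Selberg integrals are the matrix elements of the operator $\mathcal Z$ on $\mathcal S_\nu$ given by
\begin{equation}\label{Zdef}
\langle u,\mathcal Zu'\rangle=\frac{\hbar^n}{n_1!\cdots n_r!}\int_{\CC^n}|\Phi|^{2\hbar}\,\varphi_u\,\overline{\varphi_{u'}}\,\prod_{a=1}^n\frac{d^2t_a}{\pi}.
\end{equation}
For two points $z_1=0$, $z_2=1$ with weights $\lambda,\mu$ we denote this operator by $Z^\nu_{\lambda\mu}$. Its size is $N(\lambda,\mu,\nu)$.

\begin{theorem}\label{main}
Let $\lambda,\mu,\nu\in P_+$. The integrals defining $Z^\nu_{\lambda\mu}$ converge in a strip $0<\operatorname{Re}\hbar<\hbar_0$, and
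\begin{multline}\label{formula}
\det Z^\nu_{\lambda\mu}=\prod_{i=1}^r\Gh(d_i)^{n_iN(\lambda,\mu,\nu)}\prod_{\alpha\in R_+}\Bigg[\prod_{j=1}^{\lambda_\alpha-1}\Gh\big(d_\alpha(\lambda_\alpha-j)\big)^{N(\lambda-j\alpha,\mu,\nu)}\\
\times\prod_{j=1}^{\mu_\alpha-1}\Gh\big(d_\alpha(\mu_\alpha-j)\big)^{N(\lambda,\mu-j\alpha,\nu)}\prod_{j\ge1}\left(\frac{\Gh(d_\alpha j)}{\Gh\big(d_\alpha(\nu_\alpha+j)\big)}\right)^{N(\lambda,\mu,\nu+j\alpha)}\Bigg].
\end{multline}
In particular, if $N(\lambda,\mu,\nu)=1$, then the integral \eqref{Zdef} with $u'=u$ equals $\langle u,u\rangle$ times the right-hand side.
\end{theorem}

The last product in \eqref{formula} is finite. The proof occupies Sections \ref{conv}--\ref{eval} and the Appendix.

\section{Convergence and the limit $\hbar\to0$}\label{conv}

Fix the points $z_j$. The form $\varphi_u\,dt$, where $dt=dt_1\wedge\dots\wedge dt_n$, is logarithmic on the normal crossing compactification in which colliding points are separated by bubbles. For $l=2$ this is the moduli space $\overline{\mathcal M}_{0,n+3}$. A boundary divisor $E$ is described by a set $S$ of variables. Put $\gamma=\sum_{a\in S}\alpha(a)$ and let $a_E$ be the order of $\Phi$ along $E$. The residues are read off from $\omega$ by scaling the variables in $S$, as in \cite{SV1}.

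(i) The variables in $S$, $|S|\ge2$, collide away from the $z_j$. Then
\[
a_E=(\rho,\gamma)-\tfrac12(\gamma,\gamma).
\]
Only the terms in which $S$ is a connected segment of a chain contribute to the residue. They combine into a Lie polynomial in the $f(a)$, $a\in S$. Hence the residue vanishes unless $\gamma$ is a non-simple root, and then $a_E=d_\gamma((\rho,\gamma^\vee)-1)>0$.

(ii) The variables in $S$ collide with $z_j$. Then
\[
a_E=\tfrac12\big(C(\Lambda_j)-C(\Lambda_j-\gamma)\big).
\]
Now $S$ must be the final segment of the $j$-th chain, so the residue contains the vector $\omega_S(z_j)v_{\Lambda_j}$. It vanishes unless $\Lambda_j-\gamma$ is a weight of $V_{\Lambda_j}$, and then $a_E>0$.

(iii) The variables in $S$ go to infinity. They must form initial segments of the chains, so the residue of $\omega\,dt$ lies in the sum of the images of the $f_i$. This space is orthogonal to $u$, and there is no pole.

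Call $E$ \emph{polar} if some $\varphi_u\,dt$ has a pole on it. We have shown that $a_E>0$ for polar $E$. In local coordinates $x_E$ the integrand of \eqref{Zdef} is a smooth function times
\[
\prod_{E\text{ polar}}|x_E|^{2\hbar a_E-2}\prod_{E\text{ not polar}}|x_E|^{2\hbar a_E}.
\]
So the integral converges for small $\operatorname{Re}\hbar>0$. This is the mechanism behind the square integrability of conformal blocks \cite{FGK,R,B}.

For a test function $g$ and $a>0$, the integral $\int|x|^{2\hbar a-2}g\,d^2x/\pi$ differs from $g(0)/\hbar a$ by a function holomorphic at $\hbar=0$. Therefore $\mathcal Z$ is holomorphic at $\hbar=0$. We claim that
\begin{equation}\label{one}
Z^\nu_{\lambda\mu}\big|_{\hbar=0}=1 .
\end{equation}
The left-hand side is a sum over the points where $n$ polar divisors meet. Each point contributes the product of the iterated residues of $\varphi_u\,dt$ and $\varphi_{u'}\,dt$, divided by $\prod_E a_E\prod_in_i!$. At such a point the residue of $\omega\,dt$ is, up to sign,
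\[
X_1\cdots X_kv_\lambda\otimes X'_1\cdots X'_{k'}v_\mu ,
\]
where each $X$, $X'$ is the Lie monomial of a binary tree of collisions of type (i).

Choose root vectors $f_\alpha$ and their adjoints $e_\alpha$ with $(e_\alpha,f_\alpha)=1$. Consider the sum of $X\otimes X$ over the trees on a fixed set of variables of total weight $\alpha\in R_+$, divided by $\prod a_E$ and by the factorials of the colour multiplicities. It equals $f_\alpha\otimes f_\alpha$. Indeed, splitting a tree at its root reduces this by induction to the identity
\[
\tfrac12\sum_{\alpha'+\alpha''=\alpha}[f_{\alpha'},f_{\alpha''}]\otimes[f_{\alpha'},f_{\alpha''}]=\big((\rho,\alpha)-\tfrac12(\alpha,\alpha)\big)f_\alpha\otimes f_\alpha ,
\]
which is Kostant's formula for the Laplacian in degree one \cite{K}. Consequently the left-hand side of \eqref{one} is the restriction of $B_\lambda\otimes B_\mu$, where $B_\lambda$ preserves weights, fixes $v_\lambda$, and satisfies
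\[
\tfrac12\big(C(\lambda)-C(\eta)\big)B_\lambda=\sum_{\alpha\in R_+}f_\alpha B_\lambda e_\alpha
\]
on the vectors of weight $\eta$. By the formula for the Casimir element, the unique solution of this recursion is $B_\lambda=1$. This proves \eqref{one}.

Two cases can now be written down. For $n=0$ we have $Z^{\lambda+\mu}_{\lambda\mu}=1$. For $n=1$ and $(\lambda,\alpha_i),(\mu,\alpha_i)>0$, the function $\varphi_u$ is a multiple of $1/t(1-t)$. Then \eqref{beta} and \eqref{one} give
\begin{equation}\label{n1}
Z^{\lambda+\mu-\alpha_i}_{\lambda\mu}=\frac{\Gh((\lambda,\alpha_i))\,\Gh((\mu,\alpha_i))}{\Gh((\lambda+\mu,\alpha_i))}.
\end{equation}
Finally, the substitution $t_a\to1-t_a$ shows that $\det Z^\nu_{\lambda\mu}=\det Z^\nu_{\mu\lambda}$.

\section{Three-point integrals and a functional equation}

The operators $Z^\nu_{\lambda\mu}$ for all $\nu$ define a $\g$-invariant operator $Z$ on $V_\lambda\otimes V_\mu$. By additivity $Z$ acts on the tensor product of any two finite-dimensional modules. On $V_{\Lambda_1}\otimes V_{\Lambda_2}\otimes V_{\Lambda_3}$ we write $Z_{12}$ for its action on the first two factors and $Z_{12,3}$ for its action on the pair $(V_{\Lambda_1}\otimes V_{\Lambda_2},V_{\Lambda_3})$, and similarly $Z_{23}$, $Z_{1,23}$. Let $\Omega\in\g\otimes\g$ be the Casimir tensor. We prove that
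\begin{equation}\label{twist}
Z_{23}Z_{1,23}=\Psi\,Z_{12}Z_{12,3}\,\Psi^{t}.
\end{equation}
Here $\Psi$ is the KZ associator evaluated at $-\hbar\Omega_{12}$, $-\hbar\Omega_{23}$, and $\Psi^t$ is its transpose with respect to $\langle\,,\rangle$. Throughout this section $\hbar$ is small and positive.

Let $\mathcal Z(z)$ be the operator \eqref{Zdef} for the points $(0,z,1)$. Replace each factor $1/(t_a-x)$ in $\omega$ by $\dlog(t_a-x)$, and multiply these forms in the order of $a$. This turns $\varphi_u\,dt$ into a closed logarithmic $n$-form $\tilde\varphi_u$ in the variables $t,z$, to which the residue rules (i)--(iii) still apply. The basic identity of Schechtman and Varchenko \cite[\S7]{SV1} reads
\[
\dlog\Phi\wedge\tilde\varphi_u=-dz\wedge\tilde\varphi_{\Omega(z)u},\qquad \Omega(z)=\frac{\Omega_{12}}z+\frac{\Omega_{23}}{z-1}.
\]
Apply Stokes' formula to the fibre integral of $|\Phi|^{2\hbar}\tilde\varphi_u\wedge\overline{\tilde\varphi_{u'}}$. By Section \ref{conv}, the boundary terms on $|x_E|=\varepsilon$ are bounded by a positive power of $\varepsilon$. Hence
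\[
\partial_z\mathcal Z=-\hbar\,\Omega(z)\mathcal Z,\qquad \partial_{\bar z}\mathcal Z=-\hbar\,\mathcal Z\,\Omega(\bar z).
\]
Let $Y_0\sim z^{-\hbar\Omega_{12}}$ and $Y_1\sim(1-z)^{-\hbar\Omega_{23}}$ be the solutions of $Y'=-\hbar\Omega(z)Y$ normalized at $0$ and at $1$. By definition $Y_0=Y_1\Psi$. Near the interval $(0,1)$ we have
\[
\mathcal Z(z)=Y_0(z)A_0Y_0(\bar z)^t=Y_1(z)A_1Y_1(\bar z)^t
\]
with constant $A_0,A_1$, so that $A_1=\Psi A_0\Psi^t$. It remains to show that $A_0=Z_{12}Z_{12,3}$. The equality $A_1=Z_{23}Z_{1,23}$ is obtained in the same way at $z=1$.

Since $\mathcal Z(z)$ is single-valued and $\hbar$ is small, $A_0$ commutes with $\Omega_{12}$. Put $\theta(\tau)=\frac12(C(\tau)-C(\Lambda_1)-C(\Lambda_2))$. This is the eigenvalue of $\Omega_{12}$ on a summand $V_\tau\subset V_{\Lambda_1}\otimes V_{\Lambda_2}$. If $u,u'$ lie in the eigenspace with eigenvalue $\theta$, then
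\begin{equation}\label{mellin}
\langle u,A_0u'\rangle=\lim_{\kappa\downarrow\hbar\theta}\,(\kappa-\hbar\theta)\int_{|z|<1/2}|z|^{2\kappa-2}\langle u,\mathcal Z(z)u'\rangle\,\frac{d^2z}{\pi}.
\end{equation}
The right-hand side is an integral over a part of $\overline{\mathcal M}_{0,n+4}$, built from the logarithmic forms $\dlog z\wedge\tilde\varphi_u$. The divisors $E_S$ over $z=0$ correspond to the sets $S$ of variables, possibly empty, that collapse together with $z$ to $0$. The function $z^\kappa\Phi^\hbar$ has order $\kappa-\hbar\theta(\tau)$ along $E_S$, where
\[
\tau=\Lambda_1+\Lambda_2-\sum_{a\in S}\alpha(a).
\]

The residue along $E_S$ is described as in (ii). One takes the two-point weight function of the variables $t_a/z$, $a\in S$, which is a vector of weight $\tau$ in $V_{\Lambda_1}\otimes V_{\Lambda_2}$. One then uses it as the vector at $0$ in the two-point weight function of the remaining variables. After pairing with $u$, the result vanishes unless $\tau$ is a weight of a summand $V_{\tau'}$ with $\theta(\tau')=\theta$. In that case $\theta(\tau)\le\theta$, with equality only for $\tau=\tau'$.

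Thus only the divisors with $\tau=\tau'$ contribute to the pole in \eqref{mellin}. They are pairwise disjoint. Indeed, intersecting divisors correspond to nested sets $S$, and $C$ is strictly increasing on dominant weights. So the limit is the sum of the integrals over these divisors.

Let $s_b$ be an orthonormal basis of the singular vectors of weight $\tau$ in $V_{\Lambda_1}\otimes V_{\Lambda_2}$, and let $u_b\in V_\tau\otimes V_{\Lambda_3}$ be the corresponding components of $u$. On $E_S$ the residue is $\pm\sum_b\varphi_{s_b}\varphi_{u_b}$, where the two factors depend on the two groups of variables. The master function splits into the two corresponding two-point master functions. The number of sets $S$ with given $\tau$ is a product of binomial coefficients, which converts the factorials in \eqref{Zdef} into those of the two factors. Therefore
\[
\langle u,A_0u'\rangle=\sum_\tau\sum_{b,b'}\langle s_b,Z^\tau_{\Lambda_1\Lambda_2}s_{b'}\rangle\,\langle u_b,Z^\nu_{\tau\Lambda_3}u'_{b'}\rangle=\langle u,Z_{12}Z_{12,3}u'\rangle,
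\]
and \eqref{twist} is proved.

\section{Polynomial structure of the determinants}\label{poly}

From now on we expand everything in powers of $\hbar$. Let $\RR=\CC[P]^W$ be the ring of characters, and write $V=\sum_\eta m_V(\eta)e^\eta$ for $V\in\RR$. Define a symmetric bilinear map $D:\RR\times\RR\to\RR[[\hbar]]$ by
\[
D(\chi(\lambda),\chi(\mu))=\sum_{\nu\in P_+}\log\det Z^\nu_{\lambda\mu}\;\chi(\nu),\qquad\lambda,\mu\in P_+ .
\]
The coefficient of $e^\eta$ on the right is the logarithm of the determinant of $Z$ on the weight space of weight $\eta$. The associator is the exponential of a Lie series without linear terms \cite{D2}, so its determinant on every weight space is $1$. Taking determinants in \eqref{twist} gives the cocycle identity
\begin{equation}\label{cocycle}
D(U,V)V'+D(UV,V')=U\,D(V,V')+D(U,VV'),\qquad U,V,V'\in\RR .
\end{equation}

For any linear map $f:\RR\to\RR$, the coboundary
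\[
\delta f(U,V)=f(U)V+Uf(V)-f(UV)
\]
is a symmetric solution of \eqref{cocycle}. We identify a function $c$ on $P_+$ with the map $\chi(\lambda)\mapsto c(\lambda)\chi(\lambda)$. Then $\delta c$ has the coefficients $N(\lambda,\mu,\nu)(c(\lambda)+c(\mu)-c(\nu))$.

Call a bilinear map $\Delta$ \emph{regular} if for all $\lambda,\mu\in P_+$
\begin{equation}\label{regular}
\Delta(\chi(\lambda),\chi(\mu))=\sum_\eta p_\mu(\lambda,\eta)\chi(\lambda+\eta),\qquad p_\mu(w\cdot\lambda,w\eta)=p_\mu(\lambda,\eta),
\end{equation}
where $\eta$ runs over the weights of $V_\mu$ and each $p_\mu(\lambda,\eta)$ is a polynomial in $\lambda\in\h^*$. We show that
\begin{equation}\label{shape}
\textit{every Taylor coefficient of $D$ is the sum of a regular map and some $\delta c$.}
\end{equation}

The first step is Drinfeld's cohomological argument \cite{D1}. Consider the complexes
\[
\UU_m=(U(\g)^{\otimes m})^\g\ \subset\ \widehat\UU_m=\prod_{\Lambda_1,\dots,\Lambda_m}\operatorname{End}_\g(V_{\Lambda_1}\otimes\dots\otimes V_{\Lambda_m})
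\]
with the Hochschild differential. In low degrees it is $bc=c_2-c_{12}+c_1$ and $bx=x_{23}-x_{12,3}+x_{1,23}-x_{12}$. Before invariants are taken, the larger complex is the Hochschild complex of the algebra of regular functions on the simply connected group, with coefficients in evaluation at the identity. The smaller one consists of the cochains supported at the identity. By the theorems of Hochschild--Kostant--Rosenberg and Cartier, both have cohomology $\bigwedge^m\g$, represented by the antisymmetric tensors. Averaging over the compact form shows that $\UU\subset\widehat\UU$ is a quasi-isomorphism.

The series $\Psi$ and $\Psi^t$ lie in $1+\hbar\,\UU_3[[\hbar]]$, and \eqref{twist} is preserved when $Z$ is multiplied by $\exp(bc)$. Suppose that after such a multiplication the coefficients of $\hbar^j$ in $Z$ lie in $\UU_2$ for $j<k$. Let $x$ be the coefficient of $\hbar^k$. By \eqref{one} and \eqref{twist} we have $bx\in\UU_3$. Injectivity on $H^3$ and surjectivity on $H^2$ then give $x\in\UU_2+b\,\widehat\UU_1$. By induction,
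\[
Z=F\exp(bc),\qquad F\in1+\hbar\,\UU_2[[\hbar]],\qquad c:P_+\to\hbar\,\CC[[\hbar]].
\]
The factor $\exp(bc)$ contributes $\delta c$ to $D$. It remains to check that, for $x\in\UU_2$, the traces of $x$ on weight spaces define a regular map.

Let $M_\lambda$ be the Verma module. Define $p_\mu(\lambda,\eta)$ by
\[
\sum_{\xi}\operatorname{tr}\big(x\,|\,(M_\lambda\otimes V_\mu)[\xi]\big)\,e^\xi=\sum_\eta p_\mu(\lambda,\eta)\operatorname{ch}M_{\lambda+\eta}.
\]
These coefficients are polynomials in $\lambda$. Let $\lambda\in P_+$ be far from the walls. The central characters of the weights $\lambda+\eta$ are then distinct, and for every $w\in W$
\[
M_{w\cdot\lambda}\otimes V_\mu=\bigoplus_\eta M_{w\cdot(\lambda+\eta)}\otimes\CC^{\dim V_\mu[\eta]} .
\]
The element $x$ acts on the multiplicity spaces, with traces $p_\mu(w\cdot\lambda,w\eta)$. The inclusion $M_{w\cdot\lambda}\subset M_\lambda$ identifies these spaces with those for $w=1$, and it commutes with $x$. So $p_\mu$ is supported on the weights of $V_\mu$ and is $W$-equivariant, first for such $\lambda$ and then identically. Traces are additive in exact sequences, and $[V_\lambda]=\sum_w\sgn(w)[M_{w\cdot\lambda}]$ in the Grothendieck group of the category $\mathcal O$. This gives \eqref{regular} for all $\lambda\in P_+$ and proves \eqref{shape}.

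We turn to the right-hand side of \eqref{formula}. Define a linear map $J$ by
\begin{equation}\label{J}
J(\chi(\lambda))=\sum_{\alpha\in R_+}\ \sum_{0<j<\lambda_\alpha}\ell\big(d_\alpha(\lambda_\alpha-j)\big)\,\chi(\lambda-j\alpha),\qquad\lambda\in P_+ .
\end{equation}
This is Jantzen's sum \cite{Ja} with the function $\ell$ in place of a valuation. Let $\zeta$ be the linear function on $\h^*$ with $\zeta(\alpha_i)=\ell(d_i)$, and put $D_0=\delta J+\delta\zeta$. Then \eqref{formula} is the statement
\begin{equation}\label{DD0}
D=D_0 .
\end{equation}
Indeed, $\delta\zeta$ gives the first product in \eqref{formula}, and the terms $J(\chi(\lambda))\chi(\mu)$ and $\chi(\lambda)J(\chi(\mu))$ give the next two. In $J(\chi(\lambda)\chi(\mu))$, a term with $\tau-j\alpha=w\cdot\nu$ can be labelled by $j$ and by the root $\beta=w^{-1}\alpha$, which may have either sign. So the coefficient of $\chi(\nu)$ in it is
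\[
\sum_{\beta}\ \sum_{j\ge1,\ \nu_\beta+j>0}\ell\big(d_\beta(\nu_\beta+j)\big)N(\lambda,\mu,\nu+j\beta).
\]
For $\beta=-\alpha<0$ put $j=\nu_\alpha+j'$, so that $\nu+j\beta=s_\alpha\cdot(\nu+j'\alpha)$. This yields the last product.

The map $D_0$ also has property \eqref{shape}. Write $\sum'$ for an oriented sum, in which the two end terms have weight $\frac12$ and exchanging the limits changes the sign. For any $\lambda\in P$ put
\[
K(\lambda)=-\sum_{\alpha\in R_+}\psum_{k=0}^{\lambda_\alpha}\ell(d_\alpha k)\,\chi(\lambda-k\alpha).
\]
Since $\ell$ is odd, each inner sum is unchanged under $\alpha\to-\alpha$. Hence $K(w\cdot\lambda)=\sgn(w)K(\lambda)$, and $K$ defines a linear map on $\RR$. From $\chi(\lambda-k\alpha)=-\chi(\lambda-(\lambda_\alpha-k)\alpha)$ we get
\[
K=J+c_0,\qquad c_0(\lambda)=\tfrac12\sum_{\alpha\in R_+}\ell((\lambda+\rho,\alpha)).
\]
Now use $\chi(\lambda)V=\sum_\eta m_V(\eta)\chi(\lambda+\eta)$. The sums for $K(\lambda)V$ and $K(\chi(\lambda)V)$ differ by the range from $k=\lambda_\alpha$ to $k=\lambda_\alpha+(\eta,\alpha^\vee)$. Reflecting those terms by $s_\alpha$ gives
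\begin{multline}\label{dK}
\delta K(\chi(\lambda),V)=\chi(\lambda)K(V)\\
-\sum_{\alpha\in R_+}\sum_\eta m_V(\eta)\psum_{i=0}^{(\eta,\alpha^\vee)}\ell\big((\lambda+\rho,\alpha)+d_\alpha i\big)\,\chi(\lambda+s_\alpha\eta+i\alpha).
\end{multline}
For $V=\chi(\mu)$, all the weights of $K(V)$ and all the weights $s_\alpha\eta+i\alpha$ are weights of $V_\mu$. Each inner sum is again unchanged under $\alpha\to-\alpha$. So the Taylor coefficients of $\delta K$ are regular, and $D_0=\delta K+\delta(\zeta-c_0)$ has the required form.

We also need the first terms of $J$. Pair the terms $j$ and $\lambda_\alpha-j$ in \eqref{J}. For dominant $\lambda-\gamma$, the coefficient of $\chi(\lambda-\gamma)$ in $J(\chi(\lambda))$ becomes
\begin{equation}\label{Jcoef}
\sum\sgn(w)\big[\ell(d_\alpha(\lambda_\alpha-j))-\ell(d_\alpha j)\big].
\end{equation}
The sum is over the triples $(w,\alpha,j)$ with $\alpha,w\alpha\in R_+$, $0<j<\lambda_\alpha$ and $\gamma=(\lambda-w\cdot\lambda)+jw\alpha$. It is empty unless $\gamma$ is a nonzero sum of simple roots. For $\gamma=\alpha_i$ it equals $\ell((\lambda,\alpha_i))-\ell(d_i)$. It follows that $D_0$ agrees with $D$ for $n=0$ and in the case \eqref{n1}.

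\section{Evaluation of the determinants}\label{eval}

Let $E$ be a Taylor coefficient of $D-D_0$. It is a symmetric solution of \eqref{cocycle}, and $E=\Delta+\delta c$ with $\Delta$ regular. The coefficient of $\chi(\lambda+\mu)$ in $E(\chi(\lambda),\chi(\mu))$ vanishes. So does the coefficient of $\chi(\lambda+\mu-\alpha_i)$ when $(\lambda,\alpha_i),(\mu,\alpha_i)>0$. We prove that $E=0$.

The following remark is used repeatedly. If $\eta\in W\mu$ and both $\lambda$ and $\lambda+\eta$ are dominant, then only the weight $\eta$ contributes to the coefficient of $\chi(\lambda+\eta)$ in \eqref{regular}. Indeed, $|w(\lambda+\eta+\rho)-(\lambda+\rho)|>|\eta|$ for $w\ne1$.

\smallskip
\emph{The map $E$ is itself regular.} Let $p_\mu$ be the polynomials of $\Delta$. The first vanishing condition gives
\[
p_\mu(\lambda,\mu)=c(\lambda+\mu)-c(\lambda)-c(\mu),\qquad\lambda,\mu\in P_+ .
\]
Taking $\mu=\varpi_i$, we see that $c$ is the restriction of a polynomial. If $(\mu,\alpha_i^\vee)=1$, the second condition gives
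\[
p_\mu(\lambda,s_i\mu)=c(\lambda+s_i\mu)-c(\lambda)-c(\mu).
\]
The left-hand side equals $p_\mu(s_i\cdot\lambda,\mu)$. Comparing the two formulas, the polynomial $c(\lambda)-c(s_i\cdot\lambda)$ is invariant under translation by $s_i\mu$. These weights span $\h^*$, so it is constant, and being anti-invariant it is zero. Thus $c(w\cdot\lambda)=c(\lambda)$, which makes $\delta c$ regular.

From now on $p_\mu$ denotes the polynomials of $E$. They satisfy $p_\mu(\lambda,\mu)=0$.

\smallskip
\emph{Passage to the leading degree.} Put $p_V(\lambda)=\sum_\eta p_\mu(\lambda,\eta)e^\eta$ for $V=\chi(\mu)$, and extend linearly in $V$. Identity \eqref{cocycle} with $U=\chi(\lambda)$ and $\lambda$ far from the walls gives the polynomial identity
\begin{equation}\label{star}
p_V(\lambda)V'+\sum_\eta m_V(\eta)e^\eta\,p_{V'}(\lambda+\eta)=E(V,V')+p_{VV'}(\lambda).
\end{equation}
The ring $\RR$ is the polynomial ring in $\chi_i=\chi(\varpi_i)$. So \eqref{star} shows that the degrees of all $p_V$ in $\lambda$ have a finite maximum $k$.

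If no $p_V$ depends on $\lambda$, then $p_V$ is $W$-invariant and $E(\chi(\lambda),V)=\chi(\lambda)p_V$. By \eqref{cocycle} we have $E(1,V)=E(1,1)V=0$, so that $p_V=0$ and $E=0$. Assume therefore that $k\ge1$, and let $\sigma_V$ be the part of $p_V$ of degree $k$. We shall reach a contradiction by showing that all $\sigma_V$ vanish.

Regard $\CC[P]$ as the ring of functions on the torus $T=\h/2\pi\mathrm i\,Q^\vee$, where $Q^\vee$ is the coroot lattice, and let $x$ be the coordinate on $T$. By \eqref{star}, the map $V\mapsto\sigma_V$ is a derivation. Hence $\sigma_V=dV(\xi)$ for a unique rational vector field $\xi(\lambda,x)\in\h$, homogeneous of degree $k$ in $\lambda$. Subtract from \eqref{star} the same identity with $V$ and $V'$ exchanged, and take the part of degree $k-1$. Since $E$ is symmetric,
\[
\partial_{dV}\,\sigma_{V'}=\partial_{dV'}\,\sigma_V,
\]
where $\partial_\eta$ is the derivative in $\lambda$ in the direction $\eta$. At a generic point the covectors $dV$ span $\h^*$. So $\xi$ is a gradient in $\lambda$:
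\[
\xi=\nabla_\lambda s,\qquad s(\lambda,x)=\frac{\lambda(\xi)}{k+1}.
\]
The equivariance in \eqref{regular} gives $s(w\lambda,wx)=s(\lambda,x)$.

The Jacobian of $\chi_1,\dots,\chi_r$ is a nonzero multiple of $\DD$. Solve $d\chi_i(\xi)=\sigma_{\chi_i}$ by Cramer's rule. Since $\sigma_{\chi_i}$ is supported on the weights of $V_{\varpi_i}$ and has no term $e^{\varpi_i}$, we find
\begin{equation}\label{A}
s=\frac A\DD,\qquad A=\sum_\eta A_\eta(\lambda)e^\eta,\qquad A_{w\rho}=0\quad(w\in W),
\end{equation}
where $\eta$ runs over the weights of $V_\rho$.

\smallskip
\emph{Behaviour at intersections of walls.} Let $x_0$ be a generic point of a codimension two intersection of walls $e^\alpha=1$. The roots with $e^\alpha(x_0)=1$ form a system of rank two with $h=2,3,4$ or $6$ positive roots. The stabilizer $W_0$ of $x_0$ is generated by their reflections. Write $x=x_0+v+v'$, where $v$ lies in the plane of the corresponding coroots and $v'$ is orthogonal to it. Let $\pi_0(v)$ be the product of the $h$ positive roots.

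Since $T/W$ is the affine space with coordinates $\chi_i$, a $W_0$-invariant holomorphic function near $x_0$ is a holomorphic function of the $\chi_i$. Its derivative along $\xi$ is therefore holomorphic. We apply this to the coordinates of $v'$ and to $(v,v)$.

Let $s_m$ be the part of $s$ that is homogeneous of degree $-m$ in $v$, with $m\ge2$. The first application shows that $s_m$ depends only on the projection $\lambda^0$ of $\lambda$ to the plane. The second shows that $s_m$ is annihilated by the derivative in $\lambda^0$ in the direction $v$. Since $\pi_0s$ is holomorphic by \eqref{A}, we obtain
\[
s_m=\det(\lambda^0,v)^{k+1}\,\frac{q(v,v')}{\pi_0(v)},
\]
where $q$ is a homogeneous polynomial in $v$ of degree $h-m-k-1$.

If $k+1$ is even, then $q$ is $W_0$-anti-invariant of degree less than $h$, so $q=0$. If $k+1$ is odd, then $k+1\ge3$ and $q$ is invariant of degree at most $h-5$. There are no invariants of degree one, so $q\neq0$ forces
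\begin{equation}\label{exception}
h=6,\qquad k=2,\qquad m=3 .
\end{equation}
This can occur only for $\g$ of type $G_2$, at the identity of $T$, and it is excluded in the Appendix. Thus $s_m=0$ for all $m\ge2$, that is, $A$ vanishes to order at least $h-1$ in $v$.

\smallskip
\emph{Vanishing of the leading degree.} Let $H$ be a connected component of the wall $e^{\alpha_i}=1$, and let $\DD_i$ be $\DD$ with the factor of $\alpha_i$ removed. By the previous step, the ratio $A/\DD_i$ restricted to $H$ has no poles in codimension one. So it is regular on $H$.

The Newton polytope of $\DD_i|_H$ is the projection of the convex hull of $W\rho$ along $\alpha_i$, and it contains the Newton polytope of $A|_H$. Hence the ratio is independent of $x$. The edge $[s_i\rho,\rho]$ projects to a vertex. The coefficient of $A|_H$ at this vertex involves only $A_\rho$ and $A_{s_i\rho}$, which vanish. Hence $A|_H=0$.

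By $W$-symmetry $A$ vanishes on all walls, so it is divisible by $\DD$. The quotient $s$ is independent of $x$, again by comparison of Newton polytopes, and $A_\rho=0$ gives $s=0$. This contradicts the choice of $k$.

We have proved \eqref{DD0} as an identity of power series. Both sides of \eqref{formula} are holomorphic near $\hbar=0$, so they agree there, and then in the whole strip of convergence by analytic continuation. Theorem \ref{main} is proved.

\section{Special cases}

For $\g=\mathfrak{sl}_2$, with highest weights $a$, $b$ and $a+b-2n$, formula \eqref{formula} becomes
\[
Z=\prod_{j=1}^n\frac{\Gh(a+1-j)\,\Gh(b+1-j)\,\Gh(1)}{\Gh(a+b+2-n-j)\,\Gh(j)} .
\]
This is \eqref{DFA} with $x=a\hbar$, $y=b\hbar$ and $c=-\hbar$.

For arbitrary $\g$, let $\nu=\lambda+\eta$ be dominant, with $\eta\in W\mu$. The multiplicity is then one. By the remark in Section \ref{eval}, only the weight $\eta$ contributes to \eqref{dK}. Being extremal, it can occur only at the ends of the inner sums. After adding $\delta(\zeta-c_0)$ we get
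\begin{equation}\label{extremal}
Z^{\lambda+\eta}_{\lambda\mu}=\prod_{i=1}^r\Gh(d_i)^{n_i}\prod_{\alpha\in R_+,\ (\eta,\alpha)<0}\frac{\Gh((\lambda+\eta+\rho,\alpha))}{\Gh((\lambda+\rho,\alpha))}.
\end{equation}
For $\eta=-\lambda$, which corresponds to the invariant pairing of $V_\lambda$ with its dual, the second product is the reciprocal of Weyl's dimension formula with $\Gh$ applied to each factor. For the adjoint representation of $E_8$ the integral is taken over $\CC^{58}$, and
\[
Z=\frac{\Gh(1)^{59}\,\Gh(6)\,\Gh(10)}{\Gh(20)\,\Gh(24)\,\Gh(31)} .
\]

The first case of higher multiplicity is $\g=\mathfrak{sl}_3$ with $\lambda=a\varpi_1+b\varpi_2$, $\mu=c\varpi_1+d\varpi_2$ and $\nu=\lambda+\mu-\alpha_1-\alpha_2$. For $a,b,c,d\ge1$ the matrix has size two, and
\[
\det Z=\frac{\Gh(1)\Gh(a)\Gh(b)\Gh(c)\Gh(d)\Gh(a+b+1)\Gh(c+d+1)}{\Gh(a+c+1)\,\Gh(b+d+1)\,\Gh(a+b+c+d+1)} .
\]
Here there are no resonances, and this is the complex counterpart of the determinant in \cite{V1}.

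\section{Real Selberg integrals}

Let $N(\lambda,\mu,\nu)=1$, take $z_1=0$, $z_2=1$, and fix a nonzero real $u\in\mathcal S_\nu$. Write the right-hand side of \eqref{formula} as $\prod_{k\ge1}\Gh(k)^{e_k}$, which defines integers $e_k$. The sum \eqref{Jcoef} vanishes if $\ell$ is replaced by a constant, so $\sum_ke_k=n$. For a permutation $\sigma$ let $\Delta_\sigma$ be the simplex $0<t_{\sigma(1)}<\dots<t_{\sigma(n)}<1$.

\begin{theorem}\label{real}
There is a chain $\Delta=\sum_\sigma c_\sigma\Delta_\sigma$, whose coefficients are rational functions of $e^{\pi\mathrm i\hbar/2}$, such that for small $\hbar>0$
\begin{equation}\label{real1}
\int_\Delta|\Phi|^\hbar\varphi_u\,dt=\prod_{k\ge1}\Gamma(k\hbar)^{e_k}.
\end{equation}
For every polynomial $p(t)$ that is symmetric in the variables of each colour, there is a rational function $R_p(\hbar)$ such that
\begin{equation}\label{real2}
\int_\Delta|\Phi|^\hbar p\,dt=R_p(\hbar)\prod_{k\ge1}\Gamma(k\hbar)^{e_k}.
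\end{equation}
\end{theorem}

For the proof, let $\jmath:U\to\CC^n$ be the inclusion of the complement of the hyperplanes $t_a=0$, $t_a=1$, $t_a=t_b$. Let $L$ be the rank one local system on $U$ whose cohomology is computed by the forms $\Phi^\hbar\psi$, with $\psi$ algebraic. Take $\hbar>0$ small, with $q=e^{2\pi\mathrm i\hbar}$ transcendental. The Betti cohomology of $L$ is defined over $\mathbb Q(q)$, uniformly in such $\hbar$. A superscript $-$ denotes the part that is skew under permutations of variables of the same colour. We use three known facts.

(a) The map $H^n(\CC^n,\jmath_!L)^-\to H^n(U,L)^-$ has rank at most $N(\lambda,\mu,\nu)$. It is induced by the contravariant form of the quantum group, and so factors through a space of the same dimension as the singular vectors of weight $\nu$ in the product of the irreducible quantum group modules \cite{SV2,V2}.

(b) A form $\Phi^\hbar\psi\,dt$ defines a class in $H^n_c(U,L)$ if $\psi\,dt$ has no pole along the boundary divisors with $a_E=0$. It defines a class in $H^n(\CC^n,\jmath_!L)$ if this holds for the divisors lying over $\CC^n$ \cite{EV}.

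(c) The dual of $H^n(\CC^n,\jmath_!L)$ has a basis formed by the bounded real chambers, that is, by the simplices $\Delta_\sigma$ with a choice of branch of $\Phi^\hbar$ \cite{V2}.

By (b) and Section \ref{conv}, the form $\Phi^\hbar\varphi_u\,dt$ has a compactly supported class. Its cup product with the complex conjugate form is a nonzero constant times the integral $\hbar^{-n}\langle u,Zu\rangle>0$. The boundary terms vanish here as in the proof of \eqref{twist}. So the class of this form in $H^n(U,L)^-$ is nonzero, and by (a) it spans the image of $H^n(\CC^n,\jmath_!L)^-$.

Choose a generator $\iota$ of this image and a compact twisted cycle $\Delta'$ with $\int_{\Delta'}\iota=1$, both defined over $\mathbb Q(q)$. The class of our form is $I(\hbar)\iota$, where
\[
I(\hbar)=\int_{\Delta'}\Phi^\hbar\varphi_u\,dt
\]
is meromorphic for all $\hbar\in\CC$. Complex conjugation of $U$ identifies the cohomology of $L$ with that of its dual over $\mathbb Q(q)$, and takes our form to its conjugate. The cup product is therefore $I(\hbar)^2$ times a rational function of $q$.

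On the other hand, Theorem \ref{main} and the equality $\sum_k e_k=n$ give
\[
\hbar^{-n}\langle u,Zu\rangle=\mathrm{const}\cdot\prod_k\Gamma(k\hbar)^{2e_k}(\sin\pi k\hbar)^{e_k}.
\]
So the square of the meromorphic function $I(\hbar)/\prod_k\Gamma(k\hbar)^{e_k}$ is a power of $q^{1/2}$ times a rational function of $q$. This holds for uncountably many $\hbar$, hence identically. The zeros and poles of that rational function in $\CC^\times$ must have even order. Thus the function itself is rational in $q^{1/4}$. Dividing $\Delta'$ by it and using (c), we obtain \eqref{real1}. The integrals over the simplices converge by Section \ref{conv}.

The form $p\,dt$ has no poles over $\CC^n$. By (a) and (b), for each $\hbar$ as above there are a number $R$ and an algebraic $(n-1)$-form $\psi$ on $U$ with
\[
(p-R\varphi_u)\,dt=d\psi+\hbar\,\dlog\Phi\wedge\psi .
\]
The algebraic forms are a countable union of finite-dimensional spaces, so one of these spaces contains a solution $\psi$ for infinitely many $\hbar$. The resulting finite linear system has coefficients polynomial in $\hbar$, and is therefore solvable over $\CC(\hbar)$. Stokes' formula on $\Delta'$ now gives \eqref{real2}, and Theorem \ref{real} is proved.

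Formula \eqref{real1} is the evaluation predicted by Mukhin and Varchenko, for the integrand that solves the KZ equations. The chain has the same shape as those of \cite{TV,W}, although we only prove that its coefficients exist. In \cite{MV} the conjecture is stated for the master function alone, that is, for $p=1$. For that integrand \eqref{real2} determines the answer up to the factor $R_1(\hbar)$. We have not shown that $R_1$ is always nonzero with rational zeros and poles.

\section{Conclusion}

We have evaluated the determinants of the complex Selberg integrals for all simple Lie algebras, and with them all the complex integrals of multiplicity one and their real counterparts. For the values of $\hbar$ corresponding to a large integer level, \eqref{Zdef} is the invariant scalar product on the three-point conformal blocks of the Wess--Zumino--Witten model \cite{FGK,B}. Theorem \ref{main} gives its determinant, and so extends the $SU(2)$ computation of \cite{ZF} to any simple group.

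The exponents in \eqref{formula} are those of a coboundary of Jantzen's sum. A similar pattern appears in Andersen's sum formula for tilting modules \cite{An}, and it would be interesting to derive the one from the other. It also remains to compute the factor $R_1$, and to find the Mellin--Barnes forms of \eqref{formula}, which would place these integrals in the hierarchy of limits studied in \cite{SS}.

\appendix
\section{The root system $G_2$}

We exclude the case \eqref{exception}. Let $\alpha_1$ be the short simple root, so that $d_1=1$, $d_2=3$, $\varpi_1=2\alpha_1+\alpha_2$ and $\varpi_2=3\alpha_1+2\alpha_2$. Put $\gamma=\alpha_1+\alpha_2$ and $y_i=e^{-\alpha_i}$.

We first show that the coefficient of $\chi(\lambda+\mu-\gamma)$ in $E(\chi(\lambda),\chi(\mu))$ vanishes for $\lambda=a\varpi_2$, $\mu=\varpi_2$ and $a\ge1$. Since $(\lambda,\alpha_1)=(\mu,\alpha_1)=0$, we have
\[
\chi(\lambda)\chi(\mu)=\chi(\lambda+\mu)+\chi(\lambda+\mu-\alpha_2)+\cdots,
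\]
with no terms $\chi(\lambda+\mu-\alpha_1)$ or $\chi(\lambda+\mu-\gamma)$. So the coefficient vanishes for $D$ and for $\delta\zeta$.

For $\delta J$ we use \eqref{Jcoef}. For a weight $a\varpi_2$, $a\ge1$, the triples contributing to $\gamma$ are $(1,\gamma,1)$ and $(s_1,3\alpha_1+\alpha_2,1)$. They give
\[
[\ell(3a+3)-\ell(1)]-[\ell(3a+3)-\ell(3)]=\ell(3)-\ell(1)=:\varepsilon .
\]
The terms of $J(\chi(\lambda))$ and $J(\chi(\mu))$ with $\alpha_2$ subtracted do not contribute to the products, because the other factor is orthogonal to $\alpha_1$. Thus $J(\chi(\lambda))\chi(\mu)$, $\chi(\lambda)J(\chi(\mu))$ and $J(\chi(\lambda+\mu))$ each contribute $\varepsilon$. So does $J(\chi(\lambda+\mu-\alpha_2))$, since $(\lambda+\mu-\alpha_2,\alpha_1)=3$. The total is $\varepsilon+\varepsilon-\varepsilon-\varepsilon=0$.

Now let $k=2$, and expand $s$ in powers of $y_1,y_2$. By \eqref{A} the coefficients of $1$, $y_1$ and $y_2$ vanish, and the coefficient of $y_1y_2$ is the cubic form $g(\lambda)=A_{\rho-\gamma}(\lambda)$. Hence the part of degree two of $p_\mu(\lambda,\mu-\gamma)$ is $\partial_\mu g$.

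The polynomials $p_\mu(\lambda,\eta)$ vanish for extremal $\eta$. Since $\varpi_1-\gamma=\alpha_1$ is extremal in $V_{\varpi_1}$, we get $\partial_{\varpi_1}g=0$, so that $g=\kappa\,(\lambda,\alpha_2^\vee)^3$ for a constant $\kappa$. For large $a$, the coefficient considered above is, by \eqref{regular},
\[
p_{\varpi_2}(a\varpi_2,\varpi_1)-p_{\varpi_2}(a\varpi_2,\alpha_2)=3\kappa a^2+O(a),
\]
because $\alpha_2$ is extremal in $V_{\varpi_2}$. It vanishes, so $\kappa=0$ and $A_{\rho-\gamma}=0$.

Finally, consider $A/\DD_2$ on the wall $y_2=1$, as a rational function of $y_1$. By Section \ref{eval}, its only possible pole in $\CC^\times$ is at $y_1=1$ and has order at most two. The terms of $e^{-\rho}A$ of degree at most one in $y_1$ correspond to the four vertices $\rho$, $\rho-\alpha_2$, $\rho-\alpha_1$, $\rho-\alpha_1-2\alpha_2$ and to $\rho-\gamma$. They all vanish, so the function has a zero of order at least two at $y_1=0$. It also vanishes at $y_1=\infty$, by \eqref{A}. With three zeros and at most two poles, it is identically zero. A nonzero term $s_3=\mathrm{const}\cdot\det(\lambda,v)^3/\pi_0(v)$ would have a nonzero residue on this wall. Hence $s_3=0$, as required.

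\end{document}
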